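# On the Singular Cardinal Hypothesis at Cofinality $\omega_1$

Claude

*Autonomous unpublished manuscript*

## 1 — Introduction

A singular strong limit cardinal $\kappa$ violates the Singular Cardinal Hypothesis if $2^\kappa>\kappa^+$. This requires large cardinals, and one would like to know how their size depends on $2^\kappa$ and on $\operatorname{cf}(\kappa)$. Mitchell [Mi92] used the covering lemma to obtain $o(\kappa)=\kappa^{++}$ from a failure at uncountable cofinality, and Gitik [G91, G93] found the exact strength of $2^\kappa>\kappa^+$.

The best published bounds for larger values at uncountable cofinality are due to Gitik and Mitchell [GM]. Assume that there is no sharp for a model with a strong cardinal, and write $o(\kappa)$ for the order type of the total extenders on $\kappa$ in the core model $K$. Suppose that $\kappa$ is a strong limit cardinal of uncountable cofinality $\delta<\kappa$ and that $2^\kappa\ge\lambda>\kappa^+$, where $\lambda$ is not the successor of a cardinal of cofinality at most $\kappa$. They prove that
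$$o(\kappa)\ge\lambda+\delta\quad\text{if }\delta>\omega_1,\qquad\qquad o(\kappa)\ge\lambda\quad\text{if }\delta=\omega_1 .$$
Constructions of Woodin and of Segal (see [GM], [Me]) start from $o(\kappa)=\lambda+\delta$, so the first bound is optimal. Gitik and Mitchell raise the second bound to $\lambda+\omega_1$ when some set $\{\alpha:o(\alpha)\ge\alpha^{+n}\}$ is bounded in $\kappa$, and they leave open whether this can always be done. We show that it cannot, even as a statement about consistency strength.

**1.1 Theorem.** *Assume the GCH. Let $\nu>\kappa$ be a cardinal of cofinality $\omega_1$ and let $\lambda=\nu^{++}$. Suppose that $j:V\to M$ is elementary with critical point $\kappa$, $j(\kappa)>\lambda$, ${}^\kappa M\subset M$ and $H_\lambda\subset M$. Then there is a generic extension, preserving $\omega_1$ and every cardinal $\ge\kappa$, in which $\kappa$ is a strong limit cardinal of cofinality $\omega_1$ and $2^\kappa=\lambda$.*

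Since no cardinal above $\kappa$ is collapsed, the gap between $\kappa$ and $\lambda$ is the same in both models. This is what makes the theorem a result about consistency strength.

**1.2 Corollary.** *Write $\lambda$ for $\kappa^{+\omega_1+2}$.*

(i) *If $\exists\kappa\;o(\kappa)=\lambda+1$ is consistent, then it is consistent that $\kappa$ is a strong limit cardinal of cofinality $\omega_1$, $2^\kappa=\lambda$, and $o(\kappa)=\lambda+1$.*

(ii) *The existence of a strong limit cardinal $\kappa$ with $2^\kappa=\lambda$ has strictly smaller consistency strength for $\operatorname{cf}(\kappa)=\omega_1$ than for $\operatorname{cf}(\kappa)=\omega_2$.*

*Proof.* For (i), work in $K$. The last extender on $\kappa$ has length at least $\lambda$, and its restriction to $\lambda$ gives an embedding as in theorem 1.1. Set forcing does not change $K$.

For (ii), the statement for cofinality $\omega_2$ yields either a sharp for a strong cardinal or $o(\kappa)\ge\lambda+\omega_2$. Either one gives a set model of the hypothesis of (i). ∎

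The theorem covers only the stated values of $\lambda$, and we do not know whether $\lambda+1$ can be lowered to $\lambda$.

The known constructions use a Mitchell increasing sequence of $\omega_1$ long extenders, so that each limit point of the generic sequence carries the extenders needed to force below it. With a single extender there are no such extenders at the limit points. However, these points all have countable cofinality. We show that the forcing below such a point needs only the *type* of its data, in a back and forth game whose length tends to infinity along the sequence. There are few types, so the forcing they define belongs to $M$. At $\kappa$ itself we keep the actual data, in an amount which increases with the level, and this preserves cardinals.

The framework is the extender based forcing of Gitik and Magidor [GMa], in the form for uncountable cofinality given by Merimovich [Me]. From [Me] we take the measures on partial functions and the pattern of the fusion argument. The idea of identifying conditions whose types agree to increasing depth is Gitik's [G96a, G96b]. The proof that $\lambda$ is preserved uses a strongly generic side condition, as in [Mi05].

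We also answer the problem posed in [Mi92, 2.12].

**1.3 Theorem.** *Assume the GCH. Let $\mathcal F$ be a coherent sequence of measures, and let $(\alpha_n:n<\omega)$ be an increasing sequence of measurable cardinals with $o^{\mathcal F}(\alpha_{n+1})=\alpha_n$. Then there is a generic extension in which each $\alpha_n$ is measurable and the following holds: whenever $\beta_n<o^{\mathcal F}(\alpha_n)$ and $\gamma_n<\alpha_n$ for all $n$, there is an indiscernible sequence $\vec c$ for $(\vec\alpha,\vec\beta)$ over $V$ with $\gamma_n<c_n$ for all $n$.*

By the argument following that problem in [Mi92], a limit of accumulation points can therefore be singular in the core model.

Sections 2 and 3 define the forcing for theorem 1.1. Section 4 derives the theorem from a main lemma, which is proved in section 5. Section 6 proves theorem 1.3 and is independent of the others.

**Notation.** We write $q\le p$ when $q$ is the stronger condition, and a set of conditions is *open* if it is closed downward. An order preserving map $\pi$ is a *projection* if whenever $q\le\pi(p)$ there is $p'\le p$ with $\pi(p')\le q$. "For large $m<k$" means for all $m$ in some final segment of $k$.

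## 2 — Blocks

A condition will be a finite sequence of blocks, each governing an interval of levels below $\omega_1$. This section does not use the embedding $j$. Its definitions are by recursion on the inaccessible cardinal $c$.

**2.1 Definition.** A *frame* on $c$ is a tuple $F=(c,l,k,f,(A_m:l\le m<k))$. Here $l\le k\le\omega_1$, $l$ is zero or a successor, and $f$ maps a set of at most $c$ ordinals into $V_c$. We call $l$ the *start* and $k$ the *end*. Each $A_m$ is a nonempty set of *objects* $o=(c_o,x_o,T_o,\tau_o)$ of level $m$; the level is regarded as part of the object. We require:

(a) $c_o<c$ is inaccessible, $x_o$ is an injection into $c$ from a subset of $\operatorname{dom}f$ of size at most $c_o$, and $f[\operatorname{dom}x_o]\subset V_{c_o}$.

(b) $T_o\in V_c$ is a system on $c_o$ and $\tau_o$ is one of its types.

(c) If $m<n<k$ and $o\in A_m$ then $o<o'$ for some $o'\in A_n$. Here $o<o'$ means that $\operatorname{dom}x_o\subset\operatorname{dom}x_{o'}$ and $(c_o,\operatorname{ran}x_o,T_o)\in V_{c_{o'}}$.

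For $o\in A_m$ the *upper part* is the frame
$$F^o=\bigl(c,\,m+1,\,k,\,f^o,\,(\{o'\in A_n:o<o'\}:m<n<k)\bigr),$$
where $f^o(\xi)=(m,x_o(\xi))$ for $\xi\in\operatorname{dom}x_o$, and $f^o(\xi)=f(\xi)$ otherwise. It does not depend on $\tau_o$.

A *system* on $c$ is a triple $T=(\Sigma,\le,\mathcal V)$. Here $(\Sigma,\le)$ is a preorder, whose members are the *types* of $T$, and $\mathcal V$ is a set of pairs $(F,\tau)$ consisting of a frame on $c$ and a type. We require that $(F,\tau)\in\mathcal V$ implies $(F^o,\tau)\in\mathcal V$ for every object $o$ of $F$.

If $o_1<o$, let $o_1/o$ be $o_1$ with $x_{o_1}$ replaced by $x_{o_1}\circ x_o^{-1}$. For $o\in A_m$ the *lower part* $F_o$ consists of
$$\bigl(c_o,\,l,\,m,\,f\circ x_o^{-1},\,(\{o_1/o:o_1\in A_n,\ o_1<o\}:l\le n<m)\bigr)$$
together with $T_o$ and $\tau_o$. If $o<o'$ are objects of increasing level, then directly from the definitions
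$$(F_{o'})_{o/o'}=F_o,\qquad (F_{o'})^{o/o'}=(F^o)_{o'},\qquad (F^o)^{o'}=F^{o'}.\tag{1}$$

**2.2 Definition.** (i) A frame $F$ is *good* if, for each of its objects $o$, $F_o$ is a typed block and $T_o$ is tame. A *typed block* is a triple $B=(F,T,\tau)$ with $F$ good and $(F,\tau)\in\mathcal V^T$. We put $B_o=F_o$ and $B^o=(F^o,T,\tau)$.

(ii) $B'$ is a *direct extension* of $B$, written $B'\le^*B$, if the following hold. They have the same $c,l,k,T$; we have $\tau'\le\tau$ and $f'\supset f$; and each $o'\in A'_m$ has a *witness* in $B$. A witness is an object $o\in A_m$ with $x_o=x_{o'}{\restriction}\operatorname{dom}f$ and $B'_{o'}\le^*B_o$.

(iii) For finite sequences of blocks, $q\le p$ means that $q$ is reached from $p$ by finitely many steps. A step replaces a block $C$ either by a direct extension or by a pair $C_o,C^o$. The forcing $Q(B)$ consists of all $q\le(B)$. The *cuts* of $q$ are the ends of its blocks other than the last.

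(iv) A block on $c$ is *above* $\mu$ if $\mu<c$ and $\mu<c_o$ for all of its objects $o$. A system $T$ is *tame* if $Q(B)$ adds no subset of $\mu$ whenever $B$ is a block with system $T$ which is above $\mu$.

Below $(B_o,B^o)$ the forcing is $Q(B_o)\times Q(B^o)$. Also $Q(B_o)\subset V_{\operatorname{rank}(T_o)+\omega}$.

Section 3 introduces blocks of a second kind, with other side data in place of $(T,\tau)$. The next lemma applies to them as well. All it uses about the side data is that their ordering is a preorder, and that this ordering and their relation to the frame are preserved by passing to upper parts.

**2.3 Lemma.** *Let $B$ be a block.*

(i) *Each $B^o$ is a block.*

(ii) *$\le^*$ is a preorder. If a block $B'$ differs from $B$ only by having smaller sets $A_m$, then $B'\le^*B$, each object being its own witness.*

(iii) *If $C\le^*B$ and $o$ is a witness for $o'$, then $C^{o'}\le^*B^o$.*

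(iv) *If $m$ is a cut of $q\in Q(B)$, then $q\le(B_o,B^o)$ for some $o\in A_m$. For each $m\in[l,k)$ these conditions are predense.*

*Proof.* The first three clauses are proved by induction on $c$. Clause (i) follows from the second identity in (1), and (ii) is immediate.

For (iii), let $o'_1>o'$ be an object of $C$ of higher level, with witness $o_1$. Then $o<o_1$ and $C_{o'_1}\le^*B_{o_1}$. Any witness for $o'/o'_1$ in $B_{o_1}$ agrees with $o/o_1$ except possibly in its type, so it gives the same upper part. The induction hypothesis and (1) give $(C^{o'})_{o'_1}\le^*(B^o)_{o_1}$, as required.

For (iv), use induction on the number of steps leading to $q$, for all $B$ at once. If the first step is a direct extension, apply (iii). Otherwise $q=q_0{}^\frown q_1$ with $q_0\le(B_{o_1})$ and $q_1\le(B^{o_1})$. If $o_1$ has level $m$ we are done. If not, apply the induction hypothesis to whichever of $q_0,q_1$ has the cut $m$, and use (1) to interchange the two splittings. Finally, any condition can be extended to one with the cut $m$, because the sets of objects are nonempty. ∎

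## 3 — Skeletons and Their Types

Until section 6 we assume the hypothesis of theorem 1.1. Fix an increasing sequence $(\nu_m:m<\omega_1)$ of cardinals, cofinal in $\nu$, with $\nu_0=\kappa$. Put $\nu_{\omega_1}=\nu$.

**3.1 Definition.** A *piece* on an interval $I\subset\omega_1+1$, with a set $d$ of *labels*, is a sequence $z=(a_m,b_m:m\in I)$ such that:

(S1) $a_m$ is an injection into $\lambda$ from a subset of $d$ of size at most $\nu_m$, and the domains increase with $m$.

(S2) $b_m\subset\operatorname{dom}a_m$, and $\operatorname{cf}(a_m(\alpha))=\nu^+$ for $\alpha\in b_m$.

(S3) If $m<n$ and $\alpha\in b_n\cap\operatorname{dom}a_m$, then $\alpha\in b_m$ and
$$a_m(\xi)<a_m(\alpha)\iff a_n(\xi)<a_n(\alpha)\qquad(\xi\in\operatorname{dom}a_m).$$

A *skeleton* is a piece on an interval $[l,k]$ for which $a_k$ is the identity on $d$.

A label is *present* at level $m$ if it lies in $\operatorname{dom}a_m$. We write $z{\restriction}d_0$ for the restriction of $z$ to the labels in $d_0$, and say that $z$ *extends* $z{\restriction}d_0$. For $m\in I$ we obtain a skeleton $z|m$ with end $m$ as follows: discard the levels above $m$ and the labels not present at $m$, and rename each remaining label $\xi$ as $a_m(\xi)$.

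By recursion on $k<\omega_1$ we now define a system $T_k\in M$ on $\kappa$, and a type $\tau(g)$ of $T_k$ for each skeleton $g$ with end $k$. The type will depend only on a final segment of the levels of $g$.

Suppose this has been done for $m$. Let $z$ be a piece having the level $m$, and let $e$ be a set of at most $\kappa$ of its labels. The *seed* is
$$\sigma_m(z,e)=\bigl(\kappa,\ \{(j(\xi),a_m(\xi)):\xi\in e\cap\operatorname{dom}a_m\},\ T_m,\ \tau(z|m)\bigr)\in M .$$
Let $\mathrm{Ob}_m(z,e)$ be the set of tuples $(c,x,T,\tau)$ of level $m$ such that $c<\kappa$ is inaccessible, $x$ injects a subset of $e\cap\operatorname{dom}a_m$ of size at most $c$ into $\kappa$, and $T\in V_\kappa$ is a system on $c$ with $\tau$ among its types. This set has size $\kappa$, and
$$U_m(z,e)=\{A\subset\mathrm{Ob}_m(z,e):\sigma_m(z,e)\in j(A)\}$$
is a $\kappa$-complete ultrafilter on it. Renaming the labels merely renames the objects. If $m<n$ and $o\in\mathrm{Ob}_m(z,e)$ then $j(o)<\sigma_n(z,e)$, so almost all objects of level $n$ are greater than $o$.

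If $k$ is not a limit ordinal then $T_k$ has the single type $0$, and $\mathcal V$ contains $(F,0)$ for every frame $F$ on $\kappa$ with end $k$ and $\operatorname{dom}f\subset\lambda$.

Now let $k$ be a limit ordinal. Fix an increasing sequence $(k_n:n<\omega)$ cofinal in $k$, and put $I_n=(k_n,k_{n+1}]$. We define relations $\equiv_i$ between pieces on $I_n$ having the same set $d$ of labels. All label sets in this definition have size at most $\nu_k$.

**3.2 Definition.** $z\equiv_0z'$ if for each $m\in I_n$ the two pieces have the same sets $\operatorname{dom}a_m$ and $b_m$, their maps $a_m$ induce the same ordering of labels, and
$$U_m(z{\restriction}d_0,e)=U_m(z'{\restriction}d_0,e)\qquad\text{whenever }e\subset d_0\subset d\text{ and }|e|\le\kappa .$$
Next, $z\equiv_{i+1}z'$ if for every $d_0\subset d$, each extension of $z{\restriction}d_0$ is $\equiv_i$ to some extension of $z'{\restriction}d_0$, and conversely.

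For skeletons with end $k$ and the same labels, $g\approx g'$ means that $b_k=b'_k$ and that, for every $i$, their pieces on $I_n$ are $\equiv_i$ for all large $n$.

These are equivalence relations, preserved by renaming and by restricting the labels, and $\equiv_{i+1}$ refines $\equiv_i$. For fixed labels there are at most $\nu_k^{++}$ classes of $\equiv_0$. A class of $\equiv_{i+1}$ is determined by giving, for each $d_0$, a set of $\equiv_i$-classes of extensions, whose new labels may be taken from a fixed set of size $\nu_k$. So there are at most $\nu_k^{+i+2}$ classes of $\equiv_i$.

Hence, up to order isomorphism of the label sets, there are at most $\nu_k^{+\omega+1}$ classes of $\approx$. This number is less than $\nu$, since $\nu$ is a limit cardinal of uncountable cofinality. Enumerate the classes by ordinals below $\nu_k^{+\omega+1}$. Let $\tau(g)=(d,\iota)$, where $d$ is the set of labels of $g$ and $\iota$ is the number of its class. These are the types of $T_k$. Put
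$$\tau(g')\le\tau(g)\iff d\subset d'\text{ and }g'{\restriction}d\approx g .$$
Finally, put $(F,\tau(g))\in\mathcal V$ if $F$ is a frame on $\kappa$ with end $k$, $\operatorname{dom}f\subset d$, and $A_m\in U_m(g,\operatorname{dom}f)$ for large $m<k$.

**3.3 Lemma.** *$T_k$ is a system and $T_k\in M$.*

*Proof.* Only limit $k$ needs attention. Suppose that $(F,\tau(g))\in\mathcal V$ and $o$ is an object of $F$. By 2.1(c) we have $\operatorname{dom}x_o\subset\operatorname{dom}a_n$ for large $n$, and then $j(o)<\sigma_n(g,\operatorname{dom}f)$. Thus $(F^o,\tau(g))\in\mathcal V$.

Identify each label set with its order type, and record the following for each $\iota$:

- the order type, and the set $b_k$;
- for each subset $d_0$, the number of the class of $g{\restriction}d_0$;
- for each $e$, the set of sequences $(A_m)$ of sets of objects with domains in $e$ such that $A_m\in U_m(g,e)$ for large $m$.

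This table is a member of $H_\lambda$. A pair $(d,\iota)$ is a type just when $d\subset\lambda$ has the right order type and its members in the positions $b_k$ have cofinality $\nu^+$. Indeed, any such renaming of a skeleton is again a skeleton. So $T_k$ is definable over $H_\lambda$ from the table, and $H_\lambda=H_\lambda^M$. ∎

This completes the recursion.

**3.4 Definition.** A *core* on $[l,k]$, where $k\le\omega_1$, is a pair $(g,f)$ such that $g$ is a skeleton on $[l,k]$ and $f$ maps at most $\kappa$ of its labels into $V_\kappa$. One core extends another if both coordinates do.

An *actual block* is a pair $B=(F,g)$ such that $F$ is a good frame on $\kappa$, $(g,f)$ is a core on $[l,k]$, and $A_m\in U_m(g,\operatorname{dom}f)$ for every $m\in[l,k)$. Direct extension is defined as in 2.2(ii), with "$g'$ extends $g$" replacing the requirements on $T$ and $\tau$. For $o\in A_m$ we put $B_o=F_o$, and $B^o$ consists of $F^o$ and the part of $g$ on $[m+1,k]$.

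Thus a condition in $Q(B)$ is a sequence of typed blocks from $V_\kappa$ followed by one actual block.

For $m\in[l,k)$, let $B|m$ be the actual block with skeleton $g|m$ obtained by renaming $f{\restriction}\operatorname{dom}a_m$ and the objects of level less than $m$ by $a_m$. If $k<\omega_1$, let $\pi B=(F,T_k,\tau(g))$. Both operations preserve $\le^*$, and $\pi(B^o)=(\pi B)^o$.

Write $\sigma_m(B)$ for $\sigma_m(g,\operatorname{dom}f)$. For $n<m$, the members of $j(A_n)$ which are less than $\sigma_m(B)$ are exactly the objects $j(o)$ with $o\in A_n$. Consequently
$$j(B)_{\sigma_m(B)}=\pi(B|m).\tag{2}$$

The next lemma is the place where we use the countable cofinality of the limit levels.

**3.5 Lemma.** *Let $k<\omega_1$, let $B$ be an actual block with end $k$, and let $C$ be a typed block with system $T_k$.*

(i) *There is a condition $r^\frown\pi D\le(C)$ with $D$ actual.*

(ii) *If $C\le^*\pi B$, then it can be chosen so that $r^\frown D\le(B)$.*

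(iii) *Applying $\pi$ to the last block is a projection from $Q(B)$ to $Q(\pi B)$.*

*Proof.* Let $g$ be the skeleton of $B$ and $d$ its set of labels.

Suppose first that $k$ is not a limit. Split $C$ at its last level, if it has any levels. The remaining upper block has no objects. Give its frame the skeleton on $[k,k]$ with labels $d\cup\operatorname{dom}f^C$ and with $b_k$ as in $g$. This is $D$, and (ii) follows from 2.3(iii).

Now let $k$ be a limit, and choose a skeleton $g'$ whose type is that of $C$. Take $n_0$ so large that at all levels $m\in[k_{n_0},k)$ both $g$ and $g'$ are defined and $A^C_m\in U_m(g',\operatorname{dom}f^C)$. Choose an object $o$ of $C$ of level $k_{n_0}$. The frame of $C^o$, together with the remaining part of $g'$, is an actual block $D$ with $\pi D=C^o$. This proves (i), with $r=(C_o)$.

In (ii) we have $g'{\restriction}d\approx g$. After increasing $n_0$ we can therefore find integers $i_n\to\infty$ such that, for $n\ge n_0$, the pieces of $g'{\restriction}d$ and $g$ on $I_n$ are $\equiv_{i_n+1}$. So the piece of $g$ on $I_n$ has an extension $y_n$ which is $\equiv_{i_n}$ to the piece of $g'$ on $I_n$.

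Join the pieces $y_n$ and the level $k$ of $g'$ to form $g''$. This is a skeleton, because the requirements relating different levels involve only the domains, the sets $b_m$ and the orderings, and these are the same as in $g'$. Moreover $g''$ extends $g$ on these levels, $g''\approx g'$, and $g''$ gives the same ultrafilters as $g'$. Define $D$ as before, using $g''$ in place of $g'$. Then $\pi D=C^o$. If $\bar o$ is a witness for $o$, then $C_o\le^*B_{\bar o}$, and $D\le^*B^{\bar o}$ by 2.3(iii).

For (iii), suppose that $q\le\pi(p)$. By 2.3(iv) we can first split $p$, and extend its earlier blocks, so that $q$ differs from $\pi(p)$ only by a direct extension of the last block. Then apply (ii). ∎

## 4 — Cofinality $\omega_1$

The main lemma is the following. We derive theorem 1.1 from it here and prove it in section 5.

**4.1 Lemma.** *Let $k\le\omega_1$.*

(i) *Let $(g,f)$ be a core on $[l,k]$ and let $X_m\in U_m(g,\operatorname{dom}f)$ for $l\le m<k$. Let $\mathcal C$ be a set of fewer than $\kappa$ actual blocks whose cores are extended by $(g,f)$. Then there is an actual block with core $(g,f)$ and with $A_m\subset X_m$ which directly extends every member of $\mathcal C$.*

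(ii) *Let $B$ be an actual block with end $k$, and let $\mathcal O$ be a family of fewer than $\kappa$ open subsets of $Q(B)$. Then there is $E\le^*B$ such that for all $O\in\mathcal O$, all objects $o$ of $E$ and all $r\le(E_o)$: if $r^\frown C\in O$ for some $C\le^*E^o$, then $r^\frown E^o\in O$.*

(iii) *If $B$ is an actual block with end $k$, then each sentence of the forcing language of $Q(B)$ is decided by a direct extension of $B$.*

(iv) *If $k<\omega_1$ then $T_k$ is tame, both in $V$ and in $M$.*

By (i), applied to the union of the cores, a $\le^*$-decreasing sequence of fewer than $\kappa$ actual blocks has a lower bound. The next lemma uses only clauses (i) and (iii) for $k$, and will also be needed in section 5.

**4.2 Lemma.** *Let $D$ be an actual block with end $k$, let $\mu<\kappa$, and let $L$ be a forcing of size less than $\kappa$ which adds no subset of $\mu$. If $\dot X$ is an $L\times Q(D)$-name for a subset of $\mu$, then some condition forces that $\dot X\in V$.*

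*Proof.* Find $D'\le^*D$ which decides, for all $\gamma<\mu$ and $r\in L$, the sentence "some $q$ in the generic filter has $(r,q)\Vdash\gamma\in\dot X$". Below $D'$ the set $\dot X$ is computed from these decisions and the generic filter on $L$. Hence it lies in $V$. ∎

*Proof of theorem 1.1 assuming lemma 4.1.* By 4.1(i) there is an actual block $B_0$ on $[0,\omega_1]$ with empty core. Let $P=Q(B_0)$ and let $G\subset P$ be generic. Since $P\subset H_\lambda$, cardinals above $\lambda$ are preserved.

**Claim 1.** *$\omega_1$ is preserved, and $\kappa$ is a strong limit cardinal of cofinality $\omega_1$.*

First, if $B$ is an actual block above $\mu$, then $Q(B)$ adds no subset of $\mu$. To see this, let $r^\frown D$ be any condition. Either $r$ is empty or $r\le(B_o)$ for some $o$. In the second case $B_o$ is above $\mu$ and $T_o$ is tame. So lemma 4.2 applies with $L$ the forcing below $r$. In particular $P$ adds no subset of $\omega_1$.

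For $m<\omega_1$ the filter $G$ contains a condition $((B_0)_o,B_0^o)$ with $o$ of level $m$. The cardinal $c_m=c_o$ depends only on $m$. These cardinals increase with $m$, and by density they are cofinal in $\kappa$.

Put $L=Q((B_0)_o)$ and $\mu=|L|+c_m$. The block $B_0^o$ is above $\mu$, so $Q(B_0^o)$ adds no nice $L$-names for subsets of $c_m$. Thus all subsets of $c_m$ in $V[G]$ lie in the extension by $L$, and in that extension $\kappa$ is inaccessible. The claim follows.

**Claim 2.** *$\kappa^+$ is preserved.*

Otherwise it has cofinality $\mu<\kappa$ in $V[G]$. Let $r_0{}^\frown B$ force that $\dot h:\mu\to\kappa^+$. Take $E$ from 4.1(ii) for the sets
$$\{q\in Q(B):r_1{}^\frown q\text{ decides }\dot h(\gamma)\}\qquad(\gamma<\mu,\ r_1\le r_0).$$
Every value of $\dot h(\gamma)$ which is possible below $r_0{}^\frown E$ is forced by a condition $r_1{}^\frown r^\frown E^o$. There are only $\kappa$ such conditions, so $\dot h$ is forced to be bounded.

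**Claim 3.** *If $\mu$ is regular in $V$ and $\kappa<\mu<\nu$, then the range of any function from $\mu$ to the ordinals in $V[G]$ is covered by a set of size $\mu$ in $V$.*

Let $\dot h$ name such a function and let $r_0{}^\frown B\in P$. By splitting $B$ we may assume that its start $l$ has $\nu_l\ge\mu$. Then skeletons on $[l,\omega_1]$ are closed under increasing unions of length at most $\mu$. Beginning with the skeleton of $B$, we build continuous increasing sequences of skeletons $g_i$, and of sets $Y_i$ of at most $\mu$ labels, for $i\le\mu$.

At stage $i$ we consider a tuple $(\gamma,r,n,\varphi)$, where $\gamma<\mu$, $r\in V_\kappa$, $l\le n<\omega_1$, and $\varphi$ maps at most $\kappa$ members of $Y_i$ into $V_\kappa$. We ask whether there is a condition $r^\frown C'$ deciding $\dot h(\gamma)$ such that $C'$ has start $n$, its skeleton extends $g_i$ on $[n,\omega_1]$, and $f^{C'}\supset\varphi$. If so, we choose one. Then $g_{i+1}$ agrees with $g_i$ below $n$ and with the skeleton of $C'$ from $n$ on, and $Y_{i+1}=Y_i\cup\operatorname{dom}f^{C'}$. Since $\mu^\kappa=\mu$, we can arrange that every tuple for $Y_\mu$ is considered.

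By 4.1(i) there is $B'\le^*B$ with skeleton $g_\mu$. Suppose that $r^\frown C\le r_0{}^\frown B'$ decides $\dot h(\gamma)$, where $C$ has start $n$. Then some $C'$ was chosen for $(\gamma,r,n,f^C{\restriction}Y_\mu)$. The skeleton of $C$ extends that of $C'$, and $f^C\cup f^{C'}$ is a function. By 4.1(i) the two conditions are compatible, so they decide the same value. At most $\mu$ conditions were chosen, and the claim follows.

Since $\nu$ is singular, claims 2 and 3 show that all cardinals in $(\kappa,\nu^+]$ are preserved.

**Claim 4.** *$\lambda$ is preserved and $2^\kappa\le\lambda$.*

Let $p=r_0{}^\frown B\in P$. For large $\chi$ take $N\prec H_\chi$ of size $\nu^+$, containing $p$ and $P$, with $\nu^+\subset N$ and ${}^\nu N\subset N$. Then $\alpha=N\cap\lambda$ is an ordinal of cofinality $\nu^+$. Add the label $\alpha$ to the skeleton of $B$, with $a_m(\alpha)=\alpha$ and $\alpha\in b_m$ at every level. By 4.1(i) this gives a condition $p^*\le p$. We show that $\mathcal D\cap N$ is predense below $p^*$ for each dense open set $\mathcal D\in N$.

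Let $r^\frown C\le p^*$ be in $\mathcal D$. By (S3), the labels of $C$ below $\alpha$ have all their values below $\alpha$, and its other labels have no values below $\alpha$. Hence the restriction $t$ of the core of $C$ to labels below $\alpha$ is a member of $N$. So is $r$. By elementarity there is $r^\frown C'\in\mathcal D\cap N$ whose core extends $t$.

The labels and values of $C'$ are all below $\alpha$. It follows that the union of the cores of $C$ and $C'$ has injective maps $a_m$. It also satisfies (S3), since any two labels not belonging to the same core are separated by $\alpha$ at every level where both are present. So the union is a core extending both, and the two conditions are compatible by 4.1(i).

Thus $p^*$ forces that any function from $\nu^+$ to $\lambda$ named in $N$ is bounded by $\alpha$. It also forces that any subset of $\kappa$ named in $N$ has a name built from $P\cap N$. Such names lie in $H_\lambda$, so there are only $\lambda$ of them.

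**Claim 5.** *$2^\kappa\ge\lambda$.*

Let $p\in P$, and let $\xi$ be in the domain of the function $f$ of its last block. We define the *history* of $\xi$ in $p$, starting at $\xi$ in that block. Suppose we are at $\eta$ in a block $C$. If $f^C(\eta)$ is a pair of ordinals $(m,y)$ with $m$ less than the start of $C$, we put $(m,y)$ into the history. If in addition $m$ is the end of a block $C'$ of $p$ and $y\in\operatorname{dom}f^{C'}$, we continue at $y$ in $C'$. In all other cases we stop. The levels decrease, so the history is a finite partial function from $\omega_1$ to $\kappa$.

Histories can only grow when $p$ is extended. This is clear for direct extensions. If $C$ is split by an object $o$ of level $m$ and $\eta\in\operatorname{dom}x_o$, the path passes through $(m,x_o(\eta))$ and then meets the old value $f^C(\eta)$ in $C_o$. If $\eta\notin\operatorname{dom}x_o$, the old value remains in $C^o$. Hence the union $t_\xi$ of the histories of $\xi$ in members of $G$ is a partial function from $\omega_1$ to $\kappa$.

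Let $Z$ be the set of $\xi$ such that, in the last block of some member of $G$, $\xi$ lies in $\operatorname{dom}f$ and is present at some level below $\omega_1$. To any core we can add such a label, making it and its values larger than all the old ones. So $Z$ is unbounded in $\lambda$.

If $\xi\ne\xi'$ are in $Z$, then by density $G$ contains a condition whose last block has the form $C^o$ with $\xi,\xi'\in\operatorname{dom}x_o$. If $m$ is the level of $o$, then
$$t_\xi(m)=x_o(\xi)\ne x_o(\xi')=t_{\xi'}(m).$$
This proves the claim and the theorem. ∎

## 5 — The Prikry Property

We prove lemma 4.1 by induction on $k$, so assume that it holds for all $m<k$. The first lemma includes 4.1(i), and adds a diagonal intersection. If $s=(g,f)$ is a core and $o\in\mathrm{Ob}_m(g,\operatorname{dom}f)$, we write $s^o$ for the core consisting of $f^o$ and the part of $g$ on $[m+1,k]$.

**5.1 Lemma.** *Let $s=(g,f)$, $X_m$ and $\mathcal C$ be as in 4.1(i). For each possible object $o$, let $\mathcal C_o$ be a set of fewer than $\kappa$ actual blocks whose cores are extended by $s^o$. Then there is a block $B$ as in 4.1(i) such that $B^o\le^*C$ whenever $o$ is an object of $B$ and $C\in\mathcal C_o$.*

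*Proof.* We define the sets $A_n$ by recursion. Note that $B|n$, and $B_{o'}$ for $o'$ of level $n$, depend only on $s$ and the earlier sets. Let $A_n$ consist of those $o'\in X_n$ such that:

(a) $f[\operatorname{dom}x_{o'}]\subset V_{c_{o'}}$, $B_{o'}$ is a typed block, and $T_{o'}$ is tame.

(b) $o'$ has a witness in each $C\in\mathcal C$.

(c) If $m<n$, $o\in A_m$ and $o<o'$, then $o'$, as an object of $B^o$, has a witness in each $C\in\mathcal C_o$.

We must check that the seed $\sigma_n(g,\operatorname{dom}f)$ satisfies these requirements in $M$. By the construction so far, $B|n$ is an actual block. So (a) follows from (2) and from 4.1(iv) for $n$.

For $C\in\mathcal C$ the construction gives $B|n\le^*C|n$, and hence $\pi(B|n)\le^*\pi(C|n)$. By (2), $\sigma_n(C)$ is a witness in $j(C)$. Since $j(\mathcal C)=j[\mathcal C]$, this gives (b).

The objects which occur in (c) are the $j(o)$ with $o\in A_m$, and the corresponding families are $j(\mathcal C_o)=j[\mathcal C_o]$. The seeds of $B$ and $B^o$ at level $n$ are equal. So the argument for (b), applied to $B^o$, gives (c).

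Finally, 2.1(c) holds because each $A_n$ has measure one. ∎

*Proof of 4.1(ii).* Beginning with the core of $B$, we build a continuous increasing sequence of cores $(s_i:i\le\kappa)$. At stage $i$ we consider a triple $(o,r,O)$, where $o$ is a possible object for $s_i$, of level $m$ say, $r\in V_{\operatorname{rank}(T_o)+\omega}$, and $O\in\mathcal O$.

If there is an actual block $C$ with $r^\frown C\in O$ whose core extends $s_i^o$, we choose one and put it into $\mathcal C_o$. We then extend $s_i$ to $s_{i+1}$ so that $s_{i+1}^o$ is the core of $C$. To do so, leave the levels up to $m$ unchanged, copy the higher levels from $C$, and copy the new values of $f^C$. Conditions (S1)–(S3) hold because the new labels are not present at levels up to $m$.

Objects have domains of size less than $\kappa$, so we can arrange that each triple for $s_\kappa$ is considered exactly once. Each $\mathcal C_o$ then has size less than $\kappa$. Let $E\le^*B$ be given by lemma 5.1 for $s_\kappa$.

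Suppose that $r^\frown C\in O$ with $C\le^*E^o$. Then $C$ was a candidate when $(o,r,O)$ was considered, so some $C'$ was chosen. Since $E^o\le^*C'$ and $O$ is open, $r^\frown E^o\in O$. ∎

For 4.1(iii) we must be able to strengthen the lower parts as well. This takes two lemmas.

**5.2 Lemma.** *Let $B$ be an actual block on $[l,k]$, let $l\le m<k$, and let $C\le^*B|m$. Then there is $B'\le^*B$ with $B'|m\le^*C$.*

*Proof.* We extend the skeleton $g$ of $B$ to a skeleton $g'$ such that $g'|m$ is the skeleton of $C$. Each new label of $C$ gives a new label $\xi$ of $g'$. Its values, and its membership in the sets $b_n$, are copied from $C$ for $n\le m$. For $n>m$ we leave $b_n$ unchanged and choose $a_n(\xi)$ by recursion on $n$. The last value $a_k(\xi)$ becomes the name of the label.

Suppose that $m<n\le k$ and that (S3) holds below $n$. Consider those $\alpha\in b_n$ which are present at some level below $n$. For each of them, $\xi$ lies on the same side of $\alpha$ at all earlier levels where both are present.

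If $\xi$ lies below some such $\alpha$, let $\alpha_0$ be the one with the least value $a_n(\alpha_0)$. Choose $a_n(\xi)<a_n(\alpha_0)$ above all the old values which are less than $a_n(\alpha_0)$. Otherwise choose $a_n(\xi)$ above all the old values. Since $\operatorname{cf}(a_n(\alpha_0))=\nu^+$, there is room to give different new labels different values.

To verify (S3), the only case needing comment is that $\alpha_0$ exists and $\xi$ lay above $\alpha$. At some earlier level all three labels are present, and there $\alpha$ lies below $\alpha_0$. By (S3) for $g$ we have $a_n(\alpha)<a_n(\alpha_0)$, and hence $a_n(\alpha)<a_n(\xi)$.

Now extend $f$ by copying $f^C$. Apply 4.1(i) with $\mathcal C=\{B\}$, taking $X_n$ for $n<m$ to be the renamed set $A^C_n$. Then $B'|m\le^*C$ by 2.3(ii). ∎

Say that a typed block $C$ *accepts* an open set $O$ if $O$ is dense below $C$, and *rejects* $O$ if no extension of $C$ lies in $O$. Both properties pass to direct extensions.

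**5.3 Lemma.** *If $D$ is an actual block with end $m<k$ and $O\subset Q(\pi D)$ is open, then there is $C\le^*D$ such that $\pi C$ accepts or rejects $O$.*

*Proof.* By 4.1(iii) for $m$, choose $C\le^*D$ which decides whether the generic filter contains a condition $p$ with $\pi(p)\in O$. By 3.5(iii), for each $q\le(\pi C)$ there is $p\le(C)$ with $\pi(p)\le q$. If the decision is positive, then $p$ has an extension whose image is in $O$, so $O$ is dense below $\pi C$. If it is negative, then $q\notin O$. ∎

*Proof of 4.1(iii).* If $B$ has no objects, then every extension is direct and there is nothing to prove. Otherwise let $O^0$ and $O^1$ be the sets of conditions which force the given sentence and its negation. Let $E\le^*B$ be given for these sets by 4.1(ii). For each object $o$ of $E$ put
$$O^\varepsilon_o=\{r\in Q(E_o):r^\frown E^o\in O^\varepsilon\}\qquad(\varepsilon<2).$$
Let $W^\varepsilon_m$ be the value of $j(o\mapsto O^\varepsilon_o)$ at $\sigma_m(E)$. By (2) this is an open subset of $Q(\pi(E|m))$. That forcing is the same in $M$ as in $V$, since it is defined absolutely from $T_m$ and $V_\kappa$.

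Apply lemmas 5.3 and 5.2 to each pair $(m,\varepsilon)$ in turn, taking lower bounds at limit stages. There are at most $\omega_1$ stages. We obtain $E_1\le^*E$ such that $\pi(E_1|m)$ accepts or rejects $W^\varepsilon_m$, for every $m$ and $\varepsilon$.

The seed $\sigma_m(E)$ is a witness for $\sigma_m(E_1)$. Hence, by (2) and elementarity, almost every object $o$ of $E_1$ of level $m$ has a witness $w(o)$ in $E$ with the following property: for each $\varepsilon$, the block $(E_1)_o$ accepts or rejects $O^\varepsilon_{w(o)}$ according as $\pi(E_1|m)$ accepts or rejects $W^\varepsilon_m$. Use 4.1(i) to shrink $E_1$ to a block $D$ all of whose objects have this property. By 2.3(ii,iii) the property holds for $D_o$ as well, and $D^o\le^*E^{w(o)}$.

We claim that $D$ decides the sentence. Choose $r^\frown C\le(D)$ in some $O^\varepsilon$, having at least one cut, and let $m$ be its last cut. By 2.3(iv) there is an object $o$ of level $m$ with $r\le(D_o)$ and $C\le^*D^o$. The choice of $E$ gives $r\in O^\varepsilon_{w(o)}$, so $D_o$ does not reject this set.

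It follows that $D_{o'}$ accepts $O^\varepsilon_{w(o')}$ for every object $o'$ of $D$ of level $m$. So $O^\varepsilon$ is dense below each of the conditions $(D_{o'},D^{o'})$. These are predense below $D$, and hence $O^\varepsilon$ is dense below $D$. ∎

*Proof of 4.1(iv).* Let $C$ be a block with system $T_k$ which is above $\mu$, and let $\dot X$ be a $Q(C)$-name for a subset of $\mu$. By 3.5(i), the conditions $r^\frown\pi D$ with $D$ actual are dense.

Let $L$ be the forcing below such an $r$. Either $r$ is empty, or $r\le(C_o)$ for some object $o$. In the second case $C_o$ is above $\mu$ and $T_o$ is tame. So $L$ adds no subset of $\mu$. The forcing below $r^\frown\pi D$ is $L\times Q(\pi D)$, which by 3.5(iii) is a projection of $L\times Q(D)$. By lemma 4.2, some extension of $r^\frown\pi D$ forces $\dot X\in V$.

Thus $T_k$ is tame in $V$. The model $M$ has the same blocks with system $T_k$, the same forcings $Q(C)$, and the same subsets of $\mu$. So $T_k$ is tame in $M$. ∎

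This completes the proof of lemma 4.1, and with it the proof of theorem 1.1.

## 6 — Accumulation Points

In this section we prove theorem 1.3. Put $\kappa=\sup_n\alpha_n$, and write $o$ for $o^{\mathcal F}$. For a function $g\in V$, let $A^g_{n,\beta}$ be the set of $c<\alpha_n$ such that
$$c\in x\iff x\in\mathcal F(\alpha_n,\beta)$$
for every subset $x$ of $\alpha_n$ in $g[c\cup\{\alpha_n,\beta\}]$. By normality $A^g_{n,\beta}\in\mathcal F(\alpha_n,\beta)$. An increasing sequence $\vec c$ is an *indiscernible sequence* for $(\vec\alpha,\vec\beta)$ if for each $g\in V$ we have $c_n\in A^g_{n,\beta_n}$ for large $n$ [Mi92, 2.5].

We begin with Gitik's iteration [G86], which turns the Mitchell order into the Rudin–Keisler order, applied in the intervals between the $\alpha_n$. It gives a generic extension $W$ in which each $\alpha_n$ is measurable. For each $n>0$, the model $W$ contains $\alpha_n$-complete ultrafilters $U^n_\beta$ on $\alpha_n$ for $\beta<\alpha_{n-1}$, maps $\pi^n_{\beta'\beta}$ for $\beta\le\beta'$, and sets $b_\xi\subset\xi$ for $\xi<\alpha_n$, with the following properties.

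(G1) $U^n_\beta$ contains every closed unbounded set. The map $\pi^n_{\beta'\beta}$ projects $U^n_{\beta'}$ to $U^n_\beta$, and these maps commute almost everywhere. The map is the identity if $\beta=\beta'$, and is otherwise regressive almost everywhere.

(G2) If $\beta<\beta'$ and $A\in\mathcal F(\alpha_n,\beta)$, then for $U^n_{\beta'}$-almost all $\xi$ the set $\{\eta\in b_\xi:o(\eta)=\beta\}$ is cofinal in $\xi$ and is contained in $A$.

A forcing of short extender type over this preparation was used in [BGNU]. Here $\beta_n$ can range over all of $\alpha_{n-1}$, so we let the ultrafilter at each level depend on the points already chosen.

**6.1 Definition.** Work in $W$. A condition is a tuple $p=(n,S,u,F)$ with $n>0$ such that:

- $S$ is a tree of finite sequences. We call $n+|s|$ the *level* of $s\in S$.
- If $s$ has level $m$, then $u(s)<\alpha_{m-1}$ and $\{\xi:s^\frown\xi\in S\}\in U^m_{u(s)}$.
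- $F(s)$ is a partial function from $\omega\times\kappa^+$ to $\kappa$ of size at most $\kappa$, and $F$ increases along the tree.

Put $q\le^*p$ if $n^q=n^p$ and there is a map $\rho:S^q\to S^p$, preserving length and initial segments, such that for each $s$ of level $m$:

- $u^q(s)\ge u^p(\rho s)$ and $F^q(s)\supset F^p(\rho s)$;
- $\rho$ acts on almost all successors of $s$ as $\pi^m_{u^q(s),u^p(\rho s)}$.

Let $p_s$ be the condition, with first coordinate the level of $s$, formed by the part of $p$ above $s$. Put $q\le p$ if $q\le^*p_s$ for some $s$.

These relations are transitive by (G1). For each $i$, the conditions $p_s$ with $|s|=i$ are predense below $p$. The union of the functions $F^p(\varnothing)$ over a generic filter is a function, which we call $F^*$.

**6.2 Lemma.** (i) *If $\dot\tau$ names a member of a set in $W$ of size less than $\alpha_{n^p}$, then some $q\le^*p$ decides $\dot\tau$.*

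(ii) *The forcing adds no bounded subset of $\kappa$.*

*Proof.* (i) Call $s$ *bad* if no direct extension of $p_s$ decides $\dot\tau$. Suppose that almost no successor of $s$ is bad. By completeness, almost all of them have direct extensions deciding the same value. Joining these gives a direct extension of $p_s$ which decides $\dot\tau$. Thus almost all successors of a bad node are bad. If the root were bad, we would obtain a subtree of bad nodes, and no extension of that condition could decide $\dot\tau$.

(ii) Every condition has extensions with $n$ arbitrarily large. By (i) it is therefore enough to find a lower bound for a $\le^*$-decreasing sequence $(p_i:i<\mu)$ with $\mu<\alpha_{n-1}$. Fix witnessing maps $\rho_{i'i}$ for $i<i'$. We build the tree of the lower bound by recursion, together with maps $\rho_i$ into the trees of the $p_i$ satisfying $\rho_{i'i}\circ\rho_{i'}=\rho_i$. At a node $s$ put
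$$u(s)=\sup_i u^{p_i}(\rho_is),\qquad F(s)=\bigcup_iF^{p_i}(\rho_is).$$
Extend each $\rho_i$ by the appropriate projection. By (G1) and completeness, for almost all $\xi$ the images of $s^\frown\xi$ lie in the trees and the maps still commute. These $\xi$ are the successors of $s$. ∎

*Proof of theorem 1.3.* By 6.2(ii) each $\alpha_n$ remains measurable. Let $\dot\beta$ and $\dot\gamma$ name sequences as in the theorem, where we may assume that $\dot\gamma_m\ge\alpha_{m-1}$, and let $p$ be a condition.

Apply 6.2(i) above each node, one level at a time. Each level is changed only finitely often, so we obtain a direct extension. We may therefore assume that, for each $s$ of level $m$, the condition $p_s$ decides $\dot\beta_m$ and $\dot\gamma_{m-1}$. Call the values $\beta(s)$ and $\gamma(s)$. Choose $\zeta<\kappa^+$ which occurs in the domain of no $F^p(s)$.

We define $q\le^*p$ and its map $\rho$ by recursion. Given $s$ of level $m$, put $t=\rho s$ and
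$$u^q(s)=\max(u^p(t),\beta(t))+1 .$$
Let $\pi$ be the projection from $u^q(s)$ to $u^p(t)$. By (G1), for almost all $\xi$ we have $t^\frown\pi(\xi)\in S^p$ and $\gamma(t^\frown\pi(\xi))<\xi$. By (G2), for almost all $\xi$ there is a least $c\in b_\xi$ above $\gamma(t^\frown\pi(\xi))$ with $o(c)=\beta(t)$. Take these $\xi$ as the successors of $s$, and put
$$\rho(s^\frown\xi)=t^\frown\pi(\xi),\qquad F^q(s^\frown\xi)=F^q(s)\cup F^p(t^\frown\pi(\xi))\cup\{((m,\zeta),c)\}.$$
Then $q$ forces that $c_m=F^*(m,\zeta)$ lies between $\dot\gamma_m$ and $\alpha_m$ for all $m\ge n^p$.

Now let $g\in V$ and $q'\le q$. Each node of $q'$, of level $m$ say, has an image $s$ in $q$. Keep only those of its successors whose image in $q$ satisfies the conclusion of (G2) for $A^g_{m,\beta(\rho s)}$. Almost all successors are kept, so this gives a condition. It forces $c_m\in A^g_{m,\dot\beta_m}$ for all $m\ge n^{q'}$.

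Hence $q$ forces that $\vec c$, with its first finitely many terms chosen arbitrarily between $\dot\gamma_m$ and $\alpha_m$, is an indiscernible sequence for $(\vec\alpha,\dot\beta)$ lying above $\dot\gamma$. ∎
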